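\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathscr H}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spn}{span}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{\Large\bf Odd singular integral operators with few components do not detect rectifiability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{13.5cm}\small
\noindent{\bf Abstract:} For $d\geq3$ and $1\leq n\leq d-1$, we show that every odd $n$-dimensional singular integral operator in $\R^d$ with at most $d-2$ real components is bounded on a purely $n$-unrectifiable set of positive and finite measure. For homogeneous kernels the set is Ahlfors--David regular.
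\end{minipage}
\end{center}

\section{Introduction}

David and Semmes \cite{DS} proved that an Ahlfors--David regular set is uniformly rectifiable if all singular integral operators (SIOs) with smooth odd kernels are bounded on it, and asked whether the Riesz transform is enough. It is enough in dimension one \cite{MMV,Leg} and in co-dimension one \cite{NToV1,NToV2}, and a proof for regular sets in the other co-dimensions was recently announced \cite{OAI}. The wider problem of describing the kernels whose boundedness forces rectifiability is posed in \cite{CMPT,JN} for the plane and in \cite{MP} for $\R^d$. In the plane, many real-valued kernels have this property \cite{CMPT,Ch,CMT} and some do not \cite{Hu,JN}. In higher dimensions there are positive results for vector-valued kernels \cite{MPV,CP,NToV2}. Mateu and Prat \cite{MP} found counterexamples, on sets that are not regular, for co-dimension one kernels given by finite sums of odd spherical harmonics of degree at least three.

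In this note we solve the problem for real-valued odd kernels in $\R^d$, $d\geq3$: none of them has the property. We start from the method of \cite{JN,MP}, in the form that Jaye and Vempati \cite{JV} gave it for even kernels. There, finitely many moment conditions on the kernel make a ball \emph{reflectionless}, and the ball is then iterated into a Cantor set. We use a slab instead of a ball. The moment conditions now depend on the position of the slab, and for topological reasons there is always a position in which they hold.

We write $\HH^n$ for Hausdorff measure and $B(x,r)$ for closed balls. A set is \emph{purely $n$-unrectifiable} if it meets each Lipschitz image of $\R^n$ in an $\HH^n$-null set. A measure $\mu$ has \emph{$n$-growth} if $\mu(B(x,r))\leq Cr^n$ for all balls. It is \emph{$n$-regular} if also $\mu(B(x,r))\geq r^n/C$ whenever $x$ is in its support and $r$ is at most the diameter of the support. A set is $n$-regular if it is the support of such a measure, which is then comparable to $\HH^n$ on the set.

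An \emph{odd $n$-dimensional kernel} is an odd map $K:\R^d\setminus\{0\}\to\R^m$ such that, for some $\alpha\in(0,1]$,
\begin{equation}\label{cz}
|K(x)|\leq\frac{C}{|x|^n},\qquad |K(x)-K(x')|\leq\frac{C|x-x'|^\alpha}{|x|^{n+\alpha}}\quad\text{if }|x-x'|\leq\frac{|x|}2 .
\end{equation}
It is \emph{homogeneous} if $K(x)=\Omega(x/|x|)/|x|^n$. More generally, an \emph{antisymmetric kernel} is a map $K(x,y)=-K(y,x)$ such that $x\mapsto K(x+y,y)$ satisfies (\ref{cz}) uniformly in $y$. Set
$$T_\eps\mu(x)=\int_{|x-y|>\eps}K(x-y)\,d\mu(y),\qquad T_{\eps,r}=T_\eps-T_r,\qquad T_*\mu=\sup_{\eps>0}|T_\eps\mu|,$$
and similarly for antisymmetric kernels. The SIO is \emph{bounded in $L^2(\mu)$} if $\|T_\eps(f\mu)\|_{L^2(\mu)}\leq C\|f\|_{L^2(\mu)}$ for all $f$ and $\eps$. It is \emph{bounded on $E$} if this holds with $\mu=\HH^n|_E$.

Our main result is the following.

\begin{thm}\label{main}
Let $d\geq3$ and $1\leq n\leq d-1$, and let $K$ be an odd $n$-dimensional kernel in $\R^d$ with values in $\R^{d-2}$. Then the associated SIO is bounded on some compact purely $n$-unrectifiable set $E$ with $0<\HH^n(E)<\infty$. If $K$ is homogeneous, then $E$ can be taken to be $n$-regular.
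\end{thm}

With fewer components, regular examples exist without homogeneity.

\begin{thm}\label{second}
Let $1\leq n\leq d-2$, and let $K$ be an odd $n$-dimensional kernel in $\R^d$ with values in $\R^{d-n-1}$. Then the associated SIO is bounded on some compact $n$-regular purely $n$-unrectifiable set. When $n=1$, this holds for every antisymmetric kernel with values in $\R^{d-2}$.
\end{thm}

Both theorems are sharp for $n=1$. Indeed, the boundedness of any $d-1$ of the kernels $x_i/|x|^2$ controls Menger curvature \cite{MPV}, and so implies rectifiability \cite{Leg}. Thus exactly $d-1$ real kernels are needed to detect $1$-rectifiability in $\R^d$. For general $n$, the Riesz kernel has $d$ components, so the results quoted above show that the number $d-2$ in Theorem \ref{main} could be raised by at most one. We do not treat kernels with $d-1$ or more components, and in particular we prove nothing new about real kernels in the plane.

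For a coordinate of the Riesz kernel, examples can be found by symmetry. The point of Theorem \ref{main} is that no symmetry or cancellation beyond oddness is needed. The planar sets that we use are in the spirit of Huovinen's example \cite{Hu}, whose kernel $xy^2/(x^2+y^2)^2$ visibly satisfies the conditions (\ref{refhom}) below.

We write $P\lesssim Q$ if $P\leq CQ$, where $C$ may depend on $d$, on the constants in (\ref{cz}), and on the growth and regularity constants of the measures involved.

\section{The reflectionless property}

We will use the following standard form of the Borsuk--Ulam principle twice; compare \cite[Section 2.2]{Mato}.

\begin{lem}\label{parity}
Let a finite group $\Gamma$ act smoothly and freely on a closed manifold $M$, and linearly on a real vector space $W$ with $\dim W=\dim M$. Suppose that some smooth equivariant map $\Phi_0:M\to W$ vanishes on exactly one orbit, and has invertible differential there. Then every continuous equivariant map $M\to W$ has a zero.
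\end{lem}

\begin{proof}
Equivariant maps are the sections of the vector bundle $(M\times W)/\Gamma$ over $M/\Gamma$. The parity of the number of zeros is the same for all smooth sections transverse to the zero section, and it is odd for $\Phi_0$. A continuous section without zeros could be approximated by a smooth one without zeros, which is impossible.
\end{proof}

Let $V\subset\R^d$ be a subspace of dimension $n-1$. For $z\in V^\perp\setminus\{0\}$ put
$$K_V(z)=\int_VK(z+v)\,d\HH^{n-1}(v),$$
so that $K_V=K$ if $n=1$. For $\rho\geq0$ we have
\begin{equation}\label{slice}
\int_{\{v\in V:\,|z+v|\geq\rho\}}\frac{d\HH^{n-1}(v)}{|z+v|^n}\lesssim\frac1{\rho+|z|},\qquad \int_V\frac{d\HH^{n-1}(v)}{|z+v|^{n+\alpha}}\lesssim\frac1{|z|^{1+\alpha}}.
\end{equation}
Hence $K_V$ is an odd $1$-dimensional kernel on $V^\perp$, and it is homogeneous if $K$ is. For a matrix $u\in O(d)$ with columns $u_1,\dots,u_d$, define a planar kernel by
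$$K_u(x,y)=K_V(xu_1+yu_2),\qquad V=\spn(u_3,\dots,u_{n+1}).$$

The two moments of an odd $1$-dimensional planar kernel $k$ that concern us are
$$\mathcal A(k)=\lim_{L\to\infty}\int_0^Lk(s,0)\sin s\,ds,\qquad \mathcal B(k)=\lim_{L\to\infty}\int_{-L}^Lk(s,1)\,ds .$$
Both limits exist, with errors $O(L^{-\alpha})$ for $L\geq2\pi$. For $\mathcal A$, compare $k(s,0)$ with $k(s+\pi,0)$. For $\mathcal B$, note that $k(s,1)+k(-s,1)=k(s,1)-k(s,-1)=O(|s|^{-1-\alpha})$. Consequently $\mathcal A(K_u)$ and $\mathcal B(K_u)$ are bounded in terms of the constants in (\ref{cz}). By dominated convergence they are continuous in $u$, and also under pointwise convergence of kernels $K$ with common constants in (\ref{cz}).

\begin{lem}\label{frame}
If $K$ takes values in $\R^{d-2}$, then $\mathcal A(K_u)=\mathcal B(K_u)=0$ for some $u\in O(d)$.
\end{lem}

\begin{proof}
This is an instance of the Borsuk--Ulam theorem for Stiefel manifolds \cite{FH}; here is the argument. The group $\Gamma=\{\pm1\}^d$ acts freely on $O(d)$ by changing the signs of columns. Let it act on $W=\R^{d-1}\times\R^{d-2}\times\dots\times\R$ so that the $j$-th sign multiplies the $j$-th factor, $1\leq j\leq d-1$. Let $\Phi_0(u)\in W$ list the entries of $u$ below the diagonal, column by column. This equivariant map vanishes exactly on the diagonal matrices, which form one orbit. Its differential at the identity sends a skew-symmetric matrix to its entries below the diagonal, so it is invertible.

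Since $K_u$ is odd, changing the sign of $u_1$ changes the sign of $\mathcal A(K_u)$ and preserves $\mathcal B(K_u)$. Changing the sign of $u_2$ does the opposite, and the other signs have no effect. Therefore
$$u\mapsto\bigl((\mathcal A(K_u),0),\ \mathcal B(K_u),\ 0,\dots,0\bigr)\in W$$
is equivariant, and Lemma \ref{parity} gives a zero.
\end{proof}

\begin{prop}[The reflectionless property]\label{refl}
Let $K$ be as in Theorem \ref{main}. There are $u\in O(d)$ and a positive sequence $\lambda_i\to0$ such that $k=K_u$ satisfies
\begin{align}
&\lim_{i\to\infty}\int_0^\infty k(s,0)\sin\bigl((\xi+\lambda_i^{-1})s\bigr)\,ds=0\quad\text{for every }\xi\in\R,\label{refA}\\
&\lim_{i\to\infty}\int_{-\infty}^\infty k(s,\pm\lambda_i)\,ds=0,\label{refB}
\end{align}
where the integrals are understood as in the definitions of $\mathcal A$ and $\mathcal B$. If $K$ is homogeneous, then
\begin{equation}\label{refhom}
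k(x,0)=0\quad(x\neq0),\qquad\int_{-\infty}^\infty k(s,y)\,ds=0\quad(y\neq0).
\end{equation}
\end{prop}

\begin{proof}
The kernels $K^\lambda(x)=\lambda^nK(\lambda x)$ satisfy (\ref{cz}) with common constants. By the Arzel\`a--Ascoli theorem, there is a sequence $\lambda_i\to0$ along which they converge, locally uniformly away from the origin, to an odd kernel $K^0$. Choose $u$ by applying Lemma \ref{frame} to $K^0$. A change of variables gives
$$\mathcal A\bigl((K^\lambda)_u\bigr)=\int_0^\infty k(s,0)\sin(s/\lambda)\,ds,\qquad \mathcal B\bigl((K^\lambda)_u\bigr)=\int_{-\infty}^\infty k(s,\lambda)\,ds .$$
Now (\ref{refB}) follows by continuity and oddness. If $1/\lambda_i'=\xi+1/\lambda_i$, then $\lambda_i'/\lambda_i\to1$, so $K^{\lambda_i'}\to K^0$ as well. This gives (\ref{refA}). If $K$ is homogeneous, then $K^0=K$ and $\mathcal A(k)=\frac\pi2k(1,0)$, and (\ref{refhom}) follows by scaling and oddness.
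\end{proof}

The second identity in (\ref{refhom}) says that the slab $V\times\R\times[-h,h]$ is reflectionless, so that a horizontal plane can be split into two planes of half the density at no cost. The first says that a plane can be cut into strips at no cost, which restores the density. We shall alternate these two operations.

\section{Construction of the unrectifiable set and the associated measure}

In this section and the next, $u$, $V$ and $k$ are those of Proposition \ref{refl}. We identify $\spn(u_1,u_2)$ with $\R^2$, and we write $|\cdot|$ for Lebesgue measure on $\R$.

\subsection{The set $E$}

Let $X_0=[0,1]$ and $Y_0=\{0\}$. We will choose sets $X_j$ and numbers $h_j>0$ with the following properties.
\begin{itemize}
\item[(i)] $X_{j+1}\subset X_j$ is a finite union of non-degenerate closed intervals, and it contains exactly half of the length of each component of $X_j$.
\item[(ii)] The length of the longest component of $X_j$ tends to $0$.
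\item[(iii)] $h_{j+1}\leq h_j/4$, and $h_j$ is at most the length of the shortest component of $X_j$.
\end{itemize}
Put $Y_{j+1}=\{y\pm h_j:y\in Y_j\}$. For $j\geq1$, the set $Y_j$ has $2^j$ points, at mutual distances at least $\frac43h_{j-1}>4h_j$. The \emph{rectangles of generation $j$} are the sets
$$R=I\times[b-2h_j,b+2h_j],\qquad I\text{ a component of }X_j,\quad b\in Y_j .$$
They are pairwise disjoint. The rectangles of generation $j+1$ that meet $R$ are contained in it and form two rows; we call them its \emph{children}. Set
$$X=\bigcap_jX_j,\qquad Y=\Bigl\{\sum_{j\geq0}\pm h_j\Bigr\},\qquad F=X\times Y,\qquad E=U\times F,$$
where $U$ is a closed unit cube in $V$. Each $z\in F$ lies in a unique rectangle $R_j(z)$ of generation $j$.

The set $E$ is purely $n$-unrectifiable. Indeed, $|X_j|=2^{-j}$ and $|Y|\leq 2^{j+2}h_j$ for every $j$, so $|X|=|Y|=0$. Hence the projections of $E$ onto all the coordinate hyperplanes of $V\times\R^2=\R^{n+1}$ are null sets. On the other hand, a rectifiable set of positive measure in $\R^{n+1}$ meets a $C^1$ hypersurface in positive measure, and so at least one of its coordinate projections has positive measure.

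\subsection{The measure $\mu$}

Let $\nu_j$ be length measure on $X_j\times Y_j$. If $R$ is a rectangle of generation $j$ with base $I$, then $\nu_l(R)=|I|$ for all $l\geq j$. So the $\nu_j$ converge weakly to a probability measure $\nu$ with support $F$, and $\nu(R)=|I|$. We set
$$\mu=\HH^{n-1}|_U\times\nu .$$

Suppose that $\nu$ has $1$-growth, as it will in both of our applications. Then $\mu$ has $n$-growth, so $\mu\lesssim\HH^n|_E$. Conversely, $\diam R\leq5\nu(R)$ for every rectangle. Given a cube $J\subset U$, cover $J\times R'$ by cubes of side $\nu(R')$, for every rectangle $R'\subset R$ of a late generation. This shows that $\HH^n(E\cap(J\times R))\lesssim\mu(J\times R)$. Every relatively open subset of $E$ is a countable union of such sets with $\mu$-null overlaps. Therefore $\mu$ and $\HH^n|_E$ are comparable.

\section{The boundedness of the operator associated to $K$}

We use the $T(1)$-theorem in the following form, see \cite{NTV1} and \cite[Chapter 9]{To}. \emph{Let $\mu$ be a finite measure with $n$-growth, and let $K$ be an antisymmetric $n$-dimensional kernel. Suppose that for every $\eps>0$ and every cube $Q$ there is a constant $c$ with
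$$\int_Q|T_\eps\mu-c|\,d\mu\leq C\mu(2Q),$$
where $C$ is independent of $\eps$ and $Q$. Then the SIO is bounded in $L^2(\mu)$.} In particular, a uniform bound for $|T_\eps\mu|$ suffices. We also need the standard consequence of (\ref{cz}) and $n$-growth that
\begin{equation}\label{osc}
|T_\rho\mu(x)-T_\rho\mu(x')|\lesssim1\qquad\text{if }|x-x'|\leq\rho .
\end{equation}

The next lemma is well known. The proof of part (b) uses the suppressed kernels of \cite{NTV2}.

\begin{lem}\label{crit}
Let $\mu$ be a measure with $n$-growth and compact support $E$.
\begin{itemize}
\item[(a)] If $\mu$ is $n$-regular and
\begin{equation}\label{test}
\int_{B(x,r)}|T_{\eps,r}\mu|\,d\mu\lesssim r^n\qquad\text{for all }x\in E,\ 0<\eps<r,
\end{equation}
then the SIO is bounded in $L^2(\mu)$.
\item[(b)] If $T_*\mu<\infty$ on a set of positive $\mu$-measure, then the SIO is bounded in $L^2(\mu|_G)$ for some compact $G\subset E$ with $\mu(G)>0$.
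\end{itemize}
\end{lem}

\begin{proof}
(a) Let $Q$ be a cube, $x\in Q\cap E$ and $r=\min(\diam Q,\diam E)$. Then $Q\cap E\subset B(x,r)$ and $\mu(2Q)\gtrsim r^n$. With $\rho=\max(\eps,r)$, write $T_\eps\mu=T_{\eps,\rho}\mu+T_\rho\mu$. Apply (\ref{test}) to the first term, which vanishes if $\eps\geq r$, and (\ref{osc}) to the second.

(b) Choose a compact $G\subset E$ with $\mu(G)>0$ on which $T_*\mu\leq L$ for some $L$. Let $\delta(x)=\dist(x,G)$. Take a Lipschitz function $\psi$ with $\psi=1$ on $[0,2]$ and $\psi=0$ on $[3,\infty)$, and set
$$\widetilde K(x,y)=K(x-y)\,\psi\Bigl(\frac{\delta(x)+\delta(y)}{|x-y|}\Bigr).$$
The second factor is symmetric and its gradient is $O(1/|x-y|)$. So $\widetilde K$ is an antisymmetric kernel, and it agrees with $K$ on $G\times G$. The second factor equals $1$ if $|x-y|\geq2\delta(x)$, and $0$ if $|x-y|\leq\delta(x)/3$. Let $\rho=\max(\eps,2\delta(x))$, and let $x^*$ be a point of $G$ nearest to $x$. By (\ref{osc}),
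$$\widetilde T_\eps\mu(x)=T_\rho\mu(x)+O(1)=T_\rho\mu(x^*)+O(1).$$
Thus $|\widetilde T_\eps\mu|\leq L+C$. The SIO with kernel $\widetilde K$ is therefore bounded in $L^2(\mu)$, and we restrict it to $G$.
\end{proof}

We write $t_\eps$, $t_{\eps,r}$ and $t_*$ for the operators associated to $K_V$. The following lemma removes the factor $U$. It holds for every subspace $V$ of dimension $n-1$.

\begin{lem}\label{product}
Let $\nu$ be a compactly supported measure on $V^\perp$ with $1$-growth, and let $\mu=\HH^{n-1}|_U\times\nu$. If $\nu$ satisfies (\ref{test}) for the $1$-dimensional kernel $K_V$, then $\mu$ satisfies (\ref{test}) for $K$. If $t_*\nu<\infty$ $\nu$-almost everywhere, then $T_*\mu<\infty$ $\mu$-almost everywhere.
\end{lem}

\begin{proof}
We may assume that $n\geq2$. Let $x=(v,z)$, with $v\in U$ and $\delta=\dist(v,\partial U)>0$. Both $T_{\eps,r}\mu(x)$ and $t_{\eps,r}\nu(z)$ are integrals of $K(x-y)$, $y=(v',w)$, against $\HH^{n-1}|_V\times\nu$. The symmetric difference of the two domains of integration is covered by
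$$\{|z-w|\leq\eps<|x-y|\},\qquad\{|z-w|\leq r<|x-y|\},\qquad\{v'\notin U,\ |z-w|\leq r\}.$$
By (\ref{slice}), the first two sets contribute $O(1)$, and the third contributes at most a constant multiple of $\int_{B(z,r)}(\delta+|z-w|)^{-1}d\nu(w)$. Hence
$$|T_{\eps,r}\mu(x)-t_{\eps,r}\nu(z)|\lesssim1+\log^+(r/\delta).$$
The integral of the right hand side over the points $v\in U$ in a ball of radius $r$ is $O(r^{n-1})$, which gives the first assertion. For the second, fix $r$ larger than the diameter of the support of $\mu$.
\end{proof}

\subsection{Homogeneous kernels}

Assume (\ref{refhom}). Set
$$N_j=2^{j+3},\qquad \ell_0=1,\qquad h_j=\frac{\ell_j}{N_j},\qquad \ell_{j+1}=\frac{h_j}{2N_j}.$$
To obtain $X_{j+1}$, divide each component of $X_j$ into $2N_j^2$ closed intervals of equal length, and keep the first, the third, and so on. The components of $X_j$ have length $\ell_j$, and (i)--(iii) hold. The rectangles of generation $j$ have measure $\ell_j$, diameter at most $2\ell_j$, and mutual distances at least $\ell_j$.

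The measure $\nu$ is $1$-regular. To see this, let $z\in F$ and $\ell_{j+1}\leq r<\ell_j$. In generation $j$, the ball $B(z,r)$ meets only $R_j(z)$, and it meets $O(r/\ell_{j+1})$ of its children. In the other direction, $B(z,3r)$ contains $\lceil r/(2\ell_{j+1})\rceil$ consecutive children in the row of $z$. It follows that $\mu$ is $n$-regular.

For $z\in F$, define
$$F_j(z)=F\cap R_j(z)\setminus R_{j+1}(z),\qquad g_j(z)=\int_{F_j(z)}k(z-w)\,d\nu(w).$$

\begin{lem}\label{onestep}
For every $z\in F$, and every rectangle $R$ of generation $j$,
$$\int_{F_j(z)}|k(z-w)|\,d\nu(w)\lesssim1,\qquad\int_R|g_j|\,d\nu\lesssim N_j^{-\alpha/2}\nu(R).$$
\end{lem}

\begin{proof}
Since $k$ vanishes on the horizontal axis, (\ref{cz}) gives
\begin{equation}\label{flat}
|k(x,y)|\lesssim\frac{|y|^\alpha}{|(x,y)|^{1+\alpha}}.
\end{equation}
Also $\int_{|z-w|\geq\rho}|z-w|^{-1-\alpha}d\nu(w)\lesssim\rho^{-\alpha}$. Let $z=(x,y)\in F\cap R$, and let $I$ be the base of $R$. Write $F_j(z)=F'\cup F''$, where $F'$ lies in the row of children containing $z$, and $F''$ lies in the other row.

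For $w\in F'$ we have $|z-w|\geq\ell_{j+1}$, and the heights of $z$ and $w$ differ by at most $4h_{j+1}$. So (\ref{flat}) yields
$$\int_{F'}|k(z-w)|\,d\nu(w)\lesssim\Bigl(\frac{h_{j+1}}{\ell_{j+1}}\Bigr)^\alpha\leq N_j^{-\alpha}.$$
For $w\in F''$ the heights differ by an amount between $h_j$ and $3h_j$, so $\int_{F''}|k(z-w)|\,d\nu(w)\lesssim1$. This proves the first estimate.

Let $\tau=2h_j$ if $z$ is in the upper row, and $\tau=-2h_j$ otherwise. Divide $I$ into intervals $J$ of length $2\ell_{j+1}$. Each $J$ contains the base of one child in the row of $F''$, and this child has measure $|J|/2$. For $w$ in this child and $s\in J$,
$$|z-w-(x-s,\tau)|\leq2\ell_{j+1}+4h_{j+1}\leq3\ell_{j+1}\leq|\tau|/2 .$$
Hence, by (\ref{cz}),
$$\Bigl|\int_{F''}k(z-w)\,d\nu(w)-\frac12\int_Ik(x-s,\tau)\,ds\Bigr|\lesssim\int_\R\frac{\ell_{j+1}^\alpha\,ds}{|(s,\tau)|^{1+\alpha}}\lesssim N_j^{-\alpha}.$$
Now we use the reflectionless property. By (\ref{refhom}) and (\ref{flat}),
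$$\Bigl|\int_Ik(x-s,\tau)\,ds\Bigr|=\Bigl|\int_{\R\setminus I}k(x-s,\tau)\,ds\Bigr|\lesssim\Bigl(\frac{h_j}{\dist(x,\partial I)}\Bigr)^\alpha .$$
Thus $|g_j(z)|\lesssim N_j^{-\alpha/2}$ if $\dist(x,\partial I)\geq N_j^{-1/2}\ell_j$. The remaining points of $F\cap R$ have measure $O(N_j^{-1/2}\ell_j)$, and $|g_j|\lesssim1$ there. The second estimate follows.
\end{proof}

The sets $F_j(z)$ partition $F\setminus\{z\}$, and the distances from $z$ to the points of $F_j(z)$ lie in $[\ell_{j+1},2\ell_j]$. At most four of these intervals contain $\eps$ or $r$. So the first estimate of Lemma \ref{onestep} gives
$$|t_{\eps,r}\nu(z)|\leq C+\sum_{j:\,\ell_j\leq r}|g_j(z)|.$$
If $\ell_j\leq r$, then the rectangles of generation $j$ that meet $B(z_0,r)$ lie in $B(z_0,3r)$. The second estimate therefore gives
$$\int_{B(z_0,r)}|t_{\eps,r}\nu|\,d\nu\lesssim r+r\sum_jN_j^{-\alpha/2}\lesssim r .$$
By Lemmas \ref{product} and \ref{crit}(a), the SIO is bounded in $L^2(\mu)$. This proves Theorem \ref{main} for homogeneous kernels.

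\subsection{General kernels}

Now we only have (\ref{refA}) and (\ref{refB}). For $f\in L^2(\R)$ and $\tau\in\R$, put
$$H_\tau f(x)=\int_\R k(x-s,\tau)f(s)\,ds,$$
taking the principal value if $\tau=0$. The operator $H_0$ is a Fourier multiplier with the bounded odd symbol $-2i\int_0^\infty k(s,0)\sin(\xi s)\,ds$. Periodic strips are no longer harmless, so we build suitable strips from oscillations at the frequencies $1/\lambda_i$, by an argument familiar from convex integration. Write
$$\|f\|_*=\|H_0f\|_2+\sup_x\Bigl|\int_{-\infty}^xf\Bigr| .$$

\begin{lem}\label{strips}
Let $I\subset[0,1]$ be a closed interval. There are finite unions $S\subset I$ of closed intervals, with $|S|=|I|/2$, for which $\|\chi_S-\frac12\chi_I\|_*$ is arbitrarily small.
\end{lem}

\begin{proof}
For functions supported in $I$ we have $\|f\|_*\lesssim\|f\|_2$. Moreover, if $a\in L^2(I)$ and $a_i(x)=a(x)\cos(x/\lambda_i)$, then $\|a_i\|_*\to0$. For the first term of $\|a_i\|_*$ this follows from Plancherel's theorem, (\ref{refA}) and dominated convergence. For the second it follows from the Riemann--Lebesgue lemma.

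Fix $\eta\in(0,1)$, and let $\mathcal F$ be the set of real functions $f$ with $|f|\leq\frac12\chi_I$ and $\|f\|_*<\eta$. It contains $0$. Choose $f\in\mathcal F$ such that $\|f\|_2^2$ is within $\eta^2/2$ of its supremum over $\mathcal F$, and put $a=\frac12\chi_I-|f|$. Then $f+a_i\in\mathcal F$ for large $i$, and
$$\|f+a_i\|_2^2\to\|f\|_2^2+\tfrac12\|a\|_2^2 .$$
Hence $\|a\|_2\leq\eta$. The set $S=\{x\in I:f(x)\geq0\}$ satisfies $|\chi_S-\frac12\chi_I-f|=a$, so $\|\chi_S-\frac12\chi_I\|_*\lesssim\eta$. In particular $|S|=|I|/2+O(\eta)$. After a change on a set of measure $O(\eta)$, the set $S$ becomes a finite union of closed intervals of total length $|I|/2$. This increases $\|\chi_S-\frac12\chi_I\|_*$ by $O(\eta^{1/2})$ at most.
\end{proof}

The principal value potential of $\nu_j$ at $(x,y)\in X_j\times Y_j$ is
$$P_j(x,y)=\sum_{y'\in Y_j}H_{y-y'}\chi_{X_j}(x).$$
It has at worst logarithmic singularities, so $e_j=\int|P_j|\,d\nu_j$ is finite. Let $\Theta_j$ be the supremum of $\nu_j(Q)/\ell(Q)$ over all squares $Q$ with sides parallel to the axes, where $\ell(Q)$ is the side length.

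\begin{lem}\label{choice}
One can choose $h_j$ and $X_j$ so that (i)--(iii) hold, $\sup_je_j<\infty$ and $\sup_j\Theta_j\leq4$.
\end{lem}

\begin{proof}
Suppose that $X_j$ and $Y_j$ have been chosen. We first claim that
\begin{equation}\label{nojump}
H_{\pm\lambda_i}\chi_{X_j}\to H_0\chi_{X_j}\quad\text{in }L^1(X_j).
\end{equation}
Let $x\in X_j$ and $\delta=\dist(x,\partial X_j)>0$. For $\tau\neq0$,
$$H_\tau\chi_{X_j}(x)=\int_{-\delta}^\delta k(s,\tau)\,ds+\int_{\{s\in X_j:\,|x-s|\geq\delta\}}k(x-s,\tau)\,ds .$$
The first term is bounded uniformly in $\delta$ and $\tau$. For small $\tau$ it differs from $\int_{-\infty}^\infty k(s,\tau)\,ds$ by $O((|\tau|/\delta)^\alpha)$, so by (\ref{refB}) it tends to $0$ along $\tau=\pm\lambda_i$. The second term is $O(\log(2/\delta))$, and it tends to $H_0\chi_{X_j}(x)$. Dominated convergence gives (\ref{nojump}).

Take $h_j=\lambda_i/2$, with $i$ large, and consider
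$$e'=\frac14\sum_{y\in Y_{j+1}}\int_{X_j}\Bigl|\sum_{y'\in Y_{j+1}}H_{y-y'}\chi_{X_j}(x)\Bigr|\,dx .$$
If $y=b\pm h_j$ and $y'=b'\pm h_j$ with $b,b'\in Y_j$, then $H_{y-y'}\chi_{X_j}\to H_{b-b'}\chi_{X_j}$ in $L^1(X_j)$ as $i\to\infty$. This follows from the continuity of $k$ if $b\neq b'$, and from (\ref{nojump}) if $b=b'$ and $y\neq y'$. Hence $e'\to e_j$.

With $h_j$ fixed, define $X_{j+1}$ by applying Lemma \ref{strips} to each component of $X_j$. Let $f=\chi_{X_{j+1}}-\frac12\chi_{X_j}$, and let $\|f\|_*\to0$. Then $f\to0$ weak-$*$ in $L^\infty$, and the longest component of $X_{j+1}$ shrinks to zero. Also $H_0f\to0$ in $L^2$, while $H_\tau f\to0$ uniformly on $[0,1]$ for each $\tau\neq0$. Finally, $\int_{X_{j+1}}|g|\to\frac12\int_{X_j}|g|$ for each fixed $g\in L^1(X_j)$. Together these facts give $e_{j+1}\to e'$.

To estimate $\Theta_{j+1}$, let $\rho$ be the least distance between points of $Y_j$, with $\rho=1$ if $j=0$. We may assume that $h_j<\rho/4$. A square with $\ell(Q)<\rho/2$ meets at most two of the lines $\R\times\{y\}$, $y\in Y_{j+1}$, so $\nu_{j+1}(Q)\leq2\ell(Q)$. For any square, comparison with the concentric square of side $\ell(Q)+2h_j$ gives
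$$\nu_{j+1}(Q)\leq\Theta_j\bigl(\ell(Q)+2h_j\bigr)+2^{j+2}\|f\|_* ,$$
and we use this when $\ell(Q)\geq\rho/2$.

Taking first $i$ large and then $\|f\|_*$ small, we obtain (i)--(iii) together with
$$e_{j+1}\leq e_j+2^{-j},\qquad\Theta_{j+1}\leq\max(2,\Theta_j)+2^{-j}.$$
Since $\Theta_0=1$, the lemma follows.
\end{proof}

With these choices, $\nu$ has $1$-growth. Along a subsequence, the vector measures $P_j\nu_j$ converge weakly to a finite vector measure $\sigma$. We claim that for every compactly supported Lipschitz function $\varphi$,
\begin{equation}\label{weak}
\int\varphi\,d\sigma=\frac12\iint k(z-w)\bigl(\varphi(z)-\varphi(w)\bigr)\,d\nu(z)\,d\nu(w).
\end{equation}
Indeed, since $k$ is odd, the same identity holds with $P_j\nu_j$ and $\nu_j$ in place of $\sigma$ and $\nu$. We may pass to the limit because the integrand is bounded and is continuous off the diagonal, which is null for $\nu\times\nu$.

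It remains to bound $t_*\nu$, which we do by a Cotlar-type argument; compare \cite{MV}. Fix $z\in F$ and $\eps>0$, and write $B_\rho=B(z,\rho)$. Let $r=4^p\eps$, where $p\geq0$ is the least integer such that $\nu(B_{4r})\leq8\nu(B_r)$. By the minimality of $p$,
$$\frac{\nu(B_{4^q\eps})}{4^q\eps}\leq2^{q-p}\,\frac{\nu(B_r)}{r}\lesssim2^{q-p}\qquad(0\leq q\leq p).$$
Hence $|t_{\eps,4r}\nu(z)|\lesssim1$. Now take $\varphi$ with $\chi_{B_r}\leq\varphi\leq\chi_{B_{2r}}$ and Lipschitz constant $1/r$. The contribution of $B_{4r}\times B_{4r}$ to the right hand side of (\ref{weak}) is $O(\nu(B_{4r})^2/r)=O(\nu(B_r))$. By (\ref{cz}), the rest equals
$$\int\varphi(w)\int_{\R^2\setminus B_{4r}}k(w-w')\,d\nu(w')\,d\nu(w)=\bigl(t_{4r}\nu(z)+O(1)\bigr)\int\varphi\,d\nu .$$
Since $\int\varphi\,d\nu\geq\nu(B_r)\geq\nu(B_{2r})/8$, we conclude that
$$t_*\nu(z)\lesssim1+\sup_{\rho>0}\frac{|\sigma|(B(z,\rho))}{\nu(B(z,\rho))}.$$
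By the Besicovitch covering theorem, the right hand side is finite $\nu$-almost everywhere.

Lemmas \ref{product} and \ref{crit}(b) now provide a compact set $G\subset E$, with $\mu(G)>0$, such that the SIO is bounded in $L^2(\mu|_G)$. As $\mu$ is comparable to $\HH^n|_E$, the set $G$ has all the required properties. This completes the proof of Theorem \ref{main}.

\section{On regular sets for kernels that are not homogeneous}

Theorem \ref{second} rests on the following result, in which every piece of a four-corner Cantor set is rotated until the measure becomes reflectionless. The use of the symmetries of a binary tree is modelled on Gromov's proof of the waist inequality \cite{Gr}.

For a finite word $\omega$ in the letters $\pm1$, let $|\omega|$ be its length. Let $D\geq3$, and let $\mathbf e_1,\dots,\mathbf e_D$ be the standard basis of $\R^D$. A \emph{configuration} is a family of unit vectors $u_\omega\in\R^D$ such that $u_\emptyset\perp\mathbf e_1$ and $u_{\omega s}\perp u_\omega$ for $s=\pm1$. It defines points by
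$$z_\emptyset=0,\qquad z_{\omega s}=z_\omega+s2^{-|\omega|}u_\omega,$$
and, by passing to the limit, points $z_\omega$ for infinite words $\omega$.

If $|\eta|=j$ and $\omega$ begins with $\eta s$, then $|z_\omega-z_\eta|\leq2^{1-j}$. By orthogonality we also have
$$\langle z_\omega-z_\eta,su_\eta\rangle\geq2^{-j}-\sum_{l\geq j+2}2^{-l}=2^{-j-1}.$$
Therefore, if $\omega$ begins with $\eta s$ and $\omega'$ begins with $\eta(-s)$, then
\begin{equation}\label{sep}
2^{-j}\leq|z_\omega-z_{\omega'}|\leq2^{2-j}.
\end{equation}
In this section, $F$ denotes the set of points given by infinite words, and $F_\eta$ the part of $F$ given by words beginning with $\eta$. Let $\nu$ be the probability measure with $\nu(F_\eta)=2^{-|\eta|}$. By (\ref{sep}), $\nu$ is $1$-regular.

\begin{prop}\label{twist}
Let $k(z,w)$ be an antisymmetric $1$-dimensional kernel in $\R^D$ with values in $\R^{D-2}$. There is a configuration such that
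$$\Bigl|\int_{|z-w|>\eps}k(z,w)\,d\nu(w)\Bigr|\lesssim1\qquad\text{for all }z\in F,\ \eps>0 .$$
\end{prop}

\begin{proof}
Fix $N$, and let $M$ be the space of finite configurations $(u_\omega)_{|\omega|<N}$. It is an iterated bundle of spheres $\mathbb S^{D-2}$, so it is a closed manifold of dimension $(D-2)(2^N-1)$. This is also the dimension of the space $W$ of families $(a_\omega)_{|\omega|<N}$ of vectors in $\R^{D-2}$.

Let $\Gamma$ be the automorphism group of the binary tree of depth $N$. Each $\gamma\in\Gamma$ is specified by signs $\theta_\omega$, $|\omega|<N$, through the rule $\gamma(\omega s)=\gamma(\omega)(\theta_\omega s)$. It acts on both $M$ and $W$ by $(\gamma a)_{\gamma\omega}=\theta_\omega a_\omega$. The action on $M$ merely relabels the points, since $z_{\gamma\omega}(\gamma u)=z_\omega(u)$. By (\ref{sep}), it is free.

Let $\Phi_0:M\to W$ delete the first two coordinates of every $u_\omega$. This map is equivariant. It vanishes exactly when $u_\omega=\pm\mathbf e_2$ for even $|\omega|$ and $u_\omega=\pm\mathbf e_1$ for odd $|\omega|$. These $2^{2^N-1}=\#\Gamma$ zeros form one orbit. A tangent vector $(\dot u_\omega)$ in the kernel of the differential at a zero satisfies
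$$\dot u_\omega\in\spn(\mathbf e_1,\mathbf e_2),\quad \dot u_\omega\perp u_\omega,\quad \dot u_\emptyset\perp\mathbf e_1,\quad\langle\dot u_{\omega s},u_\omega\rangle+\langle u_{\omega s},\dot u_\omega\rangle=0 .$$
It vanishes, by induction on $|\omega|$. So Lemma \ref{parity} applies.

Call the words of length $N$ \emph{leaves}. For a leaf $\omega$, put
$$P(\omega)=2^{-N}\sum_{\omega'\neq\omega}k(z_\omega,z_{\omega'}),$$
where the sum is over leaves. Let $A_\eta$ be the average of $P$ over the leaves beginning with $\eta$. The map
$$u\mapsto\bigl(A_{\eta(+1)}-A_{\eta(-1)}\bigr)_{|\eta|<N}\in W$$
is continuous and equivariant, so it has a zero. For that configuration $P$ is constant. Its sum over all leaves is $0$ by antisymmetry, and so $P\equiv0$.

Let $|\eta|=j\leq N$. For a leaf $\omega$ beginning with $\eta$, let $P_\eta(\omega)$ be the part of the sum $P(\omega)$ coming from leaves $\omega'$ that do not begin with $\eta$. The remaining part has average zero over such $\omega$, by antisymmetry. Hence $P_\eta$ has average zero too. The leaves whose common initial segment with $\eta$ has length $l<j$ carry total weight $2^{-l-1}$. By (\ref{cz}) and (\ref{sep}), they contribute $O(2^{(l-j)\alpha})$ to the oscillation of $P_\eta$. It follows that $|P_\eta|\lesssim1$, uniformly in $\eta$ and $N$.

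Let $N\to\infty$ along a subsequence on which every $u_\omega$ converges. The points given by the initial segments of length $N$ of the infinite words then converge uniformly to the points of the limit configuration. So, for the limit configuration,
$$\Bigl|\int_{F\setminus F_\eta}k(z,w)\,d\nu(w)\Bigr|\lesssim1\qquad\text{for all }\eta\text{ and }z\in F_\eta .$$
Given $z$ and $\eps$, take the shortest $\eta$ such that $z\in F_\eta$ and $2^{-|\eta|}\leq\eps$. By (\ref{sep}), the sets $F\setminus F_\eta$ and $F\setminus B(z,\eps)$ differ only within $B(z,4\eps)\setminus B(z,\eps)$. This annulus contributes $O(1)$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Fix any subspace $V$ of dimension $n-1$, and identify $V^\perp$ with $\R^D$, where $D=d-n+1$. Apply Proposition \ref{twist} to $K_V(z-w)$, or to $K$ itself if $n=1$. The measure $\mu=\HH^{n-1}|_U\times\nu$ is $n$-regular, with support $E=U\times F$. The SIO is bounded in $L^2(\mu)$, by the $T(1)$-theorem if $n=1$, and by Lemmas \ref{product} and \ref{crit}(a) otherwise.

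Suppose that $E$ meets a rectifiable set in positive measure. Then $E$ has an approximate tangent $n$-plane $x+L$ at some point $x=(v,z)$ with $v$ in the interior of $U$, see \cite[Theorems 6.2 and 15.19]{Mat}. Since $E$ is regular, it follows that $\dist(y-x,L)=o(|y-x|)$ as $y\to x$ in $E$. This forces $V\subset L$, so $L=V\oplus L'$ for a line $L'\subset V^\perp$.

If $z\in F_\eta$ and $|\eta|=j\to\infty$, then $F_\eta$ lies within $o(2^{-j})$ of the line $z+L'$. So do the points $z_{\eta(+1)}$, $z_{\eta(-1)}$ and $z_{\eta(+1)(+1)}$, since they are centres of mass of subsets of $F_\eta$. But these points form a right triangle with legs $2^{1-j}$ and $2^{-j-1}$. This contradiction shows that $E$ is purely $n$-unrectifiable.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{CMPT} V. Chousionis, J. Mateu, L. Prat and X. Tolsa, \emph{Calder\'on--Zygmund kernels and rectifiability in the plane}, Adv. Math. 231 (2012), 535--568.

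\bibitem{CP} V. Chousionis and L. Prat, \emph{Some Calder\'on--Zygmund kernels and their relations to Wolff capacities and rectifiability}, arXiv:1401.6863.

\bibitem{Ch} P. Chunaev, \emph{A new family of singular integral operators whose $L^2$-boundedness implies rectifiability}, arXiv:1601.07319.

\bibitem{CMT} P. Chunaev, J. Mateu and X. Tolsa, \emph{A family of singular integral operators which control the Cauchy transform}, arXiv:1803.02854.

\bibitem{DS} G. David and S. Semmes, \emph{Singular integrals and rectifiable sets in $\R^n$: Beyond Lipschitz graphs}, Ast\'erisque 193 (1991).

\bibitem{FH} E. Fadell and S. Husseini, \emph{An ideal-valued cohomological index theory with applications to Borsuk--Ulam and Bourgin--Yang theorems}, Ergodic Theory Dynam. Systems 8$^*$ (1988), 73--85.

\bibitem{Gr} M. Gromov, \emph{Isoperimetry of waists and concentration of maps}, Geom. Funct. Anal. 13 (2003), 178--215.

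\bibitem{Hu} P. Huovinen, \emph{A nicely behaved singular integral on a purely unrectifiable set}, Proc. Amer. Math. Soc. 129 (2001), 3345--3351.

\bibitem{JN} B. Jaye and F. Nazarov, \emph{Three revolutions in the kernel are worse than one}, arXiv:1307.3678.

\bibitem{JV} B. Jaye and M. N. Vempati, \emph{Even singular integral operators that are well behaved on a purely unrectifiable set}, arXiv:2210.09522.

\bibitem{Leg} J.-C. L\'eger, \emph{Menger curvature and rectifiability}, Ann. of Math. 149 (1999), 831--869.

\bibitem{MP} J. Mateu and L. Prat, \emph{$L^2$-bounded singular integrals on a purely unrectifiable set in $\R^d$}, Ann. Fenn. Math. 46 (2021), 187--200.

\bibitem{MPV} J. Mateu, L. Prat and J. Verdera, \emph{Capacities associated with scalar signed Riesz kernels, and analytic capacity}, arXiv:1004.2170.

\bibitem{Mato} J. Matou\v sek, \emph{Using the Borsuk--Ulam Theorem}, Springer, 2003.

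\bibitem{Mat} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.

\bibitem{MMV} P. Mattila, M. Melnikov and J. Verdera, \emph{The Cauchy integral, analytic capacity, and uniform rectifiability}, Ann. of Math. 144 (1996), 127--136.

\bibitem{MV} P. Mattila and J. Verdera, \emph{Convergence of singular integrals with general measures}, J. Eur. Math. Soc. 11 (2009), 257--271.

\bibitem{NToV1} F. Nazarov, X. Tolsa and A. Volberg, \emph{On the uniform rectifiability of AD-regular measures with bounded Riesz transform operator: the case of codimension 1}, Acta Math. 213 (2014), 237--321.

\bibitem{NToV2} F. Nazarov, X. Tolsa and A. Volberg, \emph{The Riesz transform, rectifiability, and removability for Lipschitz harmonic functions}, Publ. Mat. 58 (2014), 517--532.

\bibitem{NTV1} F. Nazarov, S. Treil and A. Volberg, \emph{The $Tb$-theorem on non-homogeneous spaces}, Acta Math. 190 (2003), 151--239.

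\bibitem{NTV2} F. Nazarov, S. Treil and A. Volberg, \emph{The $Tb$-theorem on non-homogeneous spaces that proves a conjecture of Vitushkin}, arXiv:1401.2479.

\bibitem{OAI} OpenAI, \emph{Riesz transforms and uniform rectifiability in higher codimension}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{To} X. Tolsa, \emph{Analytic Capacity, the Cauchy Transform, and Non-homogeneous Calder\'on--Zygmund Theory}, Birkh\"auser, 2014.

\end{thebibliography}

\end{document}
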